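\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\ol}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\grdim}{dim^{\bullet}}
\DeclareMathOperator{\grrk}{rk^{\bullet}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The Dyer--Lusztig unimodality conjecture via tilting complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
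\maketitle

\begin{abstract}
\noindent
Each Bruhat interval in a Coxeter group carries a polynomial which, for Weyl groups, records the intersection cohomology of a Richardson variety. Dyer and Lusztig conjectured that this polynomial is always unimodal. We prove their conjecture for all Coxeter groups. The polynomial is the graded dimension of a Jordan--H\"older multiplicity space of a tilting complex of Soergel modules, and we show that monodromy satisfies the hard Lefschetz theorem and the Hodge--Riemann relations on this space. The same argument gives the unimodality of all coefficients of the mixed products $C'_xC_y$ in the Kazhdan--Lusztig basis $\{C_z\}$.
\end{abstract}

\section{Introduction}

Many positivity statements in Kazhdan--Lusztig theory were first proved for Weyl groups, using the geometry of flag varieties, and later turned out to hold for every Coxeter group. Examples are the nonnegativity of Kazhdan--Lusztig polynomials and of their inverses \cite{KL2,EW1}, and the unimodality of the structure constants of the Kazhdan--Lusztig basis \cite{EW2}. The general proofs are due to Elias and Williamson. They show that Soergel bimodules have the Hodge theory expected of the intersection cohomology of Schubert varieties, even when no such varieties exist.

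It is less clear how to do this for Richardson varieties, which are the intersections of Schubert varieties with opposite Schubert varieties. In a finite Coxeter group the longest element exchanges the two families, so Soergel bimodules account for both. In an infinite group this symmetry is lost. Opposite Schubert varieties become infinite-dimensional, and the Bott--Samelson construction gives no access to them.

Fix a Coxeter system $(W,S)$ with length function $|\cdot|$. For $z\le x$ in $W$, Dyer and Lusztig \cite[\S6]{DLu} consider the polynomial
\[
\Xi_{z,x}(q)=\sum_{z\le u\le u'\le x}Q_{z,u}(q)\,R_{u,u'}(q)\,P_{u',x}(q),
\]
where $P$, $Q$ and $R$ are the Kazhdan--Lusztig polynomials, their inverses, and the $R$-polynomials. It is monic and palindromic of degree $|x|-|z|$. It is also the $Z$-polynomial of the interval $[z,x]$ in the sense of Proudfoot \cite{Pro}. When $W$ is a Weyl group, $\Xi_{z,x}$ is the intersection cohomology Poincar\'e polynomial of a Richardson variety \cite{Pro,DLu}, so it is unimodal by the hard Lefschetz theorem. Dyer and Lusztig expect unimodality to hold in general \cite[8(a)]{DLu}. Our main result confirms this.

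\begin{thm}\label{thm:DL}
Let $W$ be any Coxeter group, let $z\le x$, and write $\Xi_{z,x}=\sum_{i=0}^n a_iq^i$ with $n=|x|-|z|$. Then
\[
1=a_0\le a_1\le\dots\le a_{\lfloor (n+1)/2\rfloor}.
\]
\end{thm}

For finite $W$ this is deduced from \cite{DLe,EW2} in \cite[\S8]{DLu}, where a geometric route for crystallographic $W$ is also indicated. For arbitrary $W$, the nonnegativity of the $a_i$ and the case $z=\id$ follow from \cite{EW1}. Recently Gao, Gui, Zeng and Zhang \cite{GGZZ} established a Hodge theory for certain rings attached to arbitrary Bruhat intervals. Those rings model Chow quotients of Richardson varieties, and their Hilbert series are the Chow polynomials of the intervals, not the $\Xi_{z,x}$.

Theorem \ref{thm:DL} is a special case of a statement about the two Kazhdan--Lusztig bases $b_x=C'_x$ and $t_x=C_x$ of the Hecke algebra. Put $v=q^{-1/2}$ and $[k]=v^{1-k}+v^{3-k}+\dots+v^{k-1}$, and define Laurent polynomials $\xi_{x,y}^z$ by
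\[
b_x\,t_y=\sum_{z\in W}\xi_{x,y}^z\,t_z .
\]
By \cite[7(a)]{DLu} we have $\xi^z_{x,\id}=v^{|x|-|z|}\,\Xi_{z,x}(v^{-2})$.

\begin{thm}\label{thm:mixed}
For all $x,y,z\in W$, the Laurent polynomial $\xi_{x,y}^z$ is a sum of quantum numbers $[k]$ with $k\ge1$ and $k\equiv |x|+|y|-|z|+1 \pmod 2$.
\end{thm}

The nonnegativity of $\xi_{x,y}^z$ is one of the positivity properties studied by Dyer \cite{Dye}. For finite $W$ these polynomials are, up to relabelling, the usual structure constants \cite{DLe}, and Theorem \ref{thm:mixed} follows from \cite{EW2}. For infinite $W$ they form a different family.

To prove these statements we need a vector space that can stand in for the intersection cohomology of a Richardson variety. We take it from the work of Baine and Hone \cite{BH}. They show that the graded Jordan--H\"older multiplicities of tilting sheaves on a flag variety are, in characteristic zero, the intersection Betti numbers of Richardson varieties for the dual group. Tilting objects make sense for every Coxeter group, as complexes of Soergel modules \cite{ARV}, so we use their theorem as a definition. The part of an ample class is played by the monodromy operator $N_\rho$ attached to a regular dominant coweight $\rho$. Write $H_z(C)$ for the graded multiplicity space of the simple object indexed by $z$ in a perverse complex $C$, and $B_y$ for the indecomposable Soergel bimodule indexed by $y$.

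\begin{thm}\label{thm:Hodge}
For each $x\in W$ there is an indecomposable tilting complex $T_x$ with the following properties, for all $y,z\in W$ and all regular dominant $\rho$.
\begin{enumerate}
\item The complex $T_xB_y$ is perverse, and $H=H_z(T_xB_y)$ has graded dimension $\xi_{x,y}^z$.
\item For $k\ge0$ the map $N_\rho^k:H^{-k}\to H^k$ is an isomorphism.
\item The space $H$ has a nondegenerate symmetric form, independent of $\rho$, for which $N_\rho$ is self-adjoint. For nonzero $h\in H^{-k}$ with $N_\rho^{k+1}h=0$ it satisfies
\[
(-1)^{(|x|+|y|-|z|-k)/2}\,\la h,N_\rho^kh\ra>0 .
\]
\end{enumerate}
\end{thm}

The character of $T_x$ is already known from the Koszul duality of Riche and Vay \cite{RV} together with \cite{EW1}. The new content is in parts 2 and 3, and our proof recovers the character without Koszul duality.

In Section \ref{sec:complexes} we set up multiplicity spaces, tilting complexes and monodromy. In Section \ref{ssec:main} we prove Theorem \ref{thm:Hodge}, assuming a list of formal properties of a category of deformed tilting complexes. The induction there follows the scheme of \cite{EW1}, which goes back to de Cataldo and Migliorini \cite{dCM}. It runs over $x$ alone and treats all $y$ and $z$ at once, which is how we avoid opposite Schubert varieties. The required category is constructed in Section \ref{ssec:construction}, and its properties are checked in Section \ref{ssec:verification}. It is an explicit form of the free-monodromic tilting category of \cite{BY,AMRW,RV}, written with curved complexes as in \cite{GH}, and equipped here with bilinear forms.

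\section{Multiplicity spaces of perverse complexes}\label{sec:complexes}

This section collects the results we quote and fixes our conventions for complexes. Any given elements of $W$ lie in a standard parabolic subgroup of finite rank, so we assume that $S$ is finite. For a graded vector space $U$ we write $\grdim U=\sum_i (\dim U^i)v^i$, and we define the graded rank $\grrk$ of a graded free module in the same way.

\subsection{Recollections on the Hecke algebra}

The Hecke algebra $\cH$ has a standard basis $\{\delta_x\}$ over $\Z[v,v^{-1}]$, with quadratic relations $(\delta_s+v)(\delta_s-v^{-1})=0$. The element $b_x$ is the unique bar-invariant element of $\delta_x+\sum_{w<x}v\Z[v]\delta_w$. By \cite{KL1},
\begin{equation}\label{eq:mult}
b_ub_s=\begin{cases}(v+v^{-1})\,b_u&\text{if }us<u,\\ b_{us}+\sum_{w<u}c_w\,b_w&\text{if }us>u,\end{cases}
\end{equation}
where $c_w\in\Z$ vanishes unless $|w|\equiv|us|\pmod 2$.

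Let $\kappa$ be the ring involution of $\cH$ with $\kappa(v)=-v^{-1}$ and $\kappa(\delta_x)=\delta_x$. It commutes with the bar involution, and $t_x=\kappa(b_x)$. In particular $t_s=b_s-v-v^{-1}$. We use the bilinear pairing $(-,-)$ on $\cH$ for which $\{\delta_x\}$ is orthonormal. It satisfies
\begin{equation}\label{eq:ortho}
(b_x,b_x)\in1+v\Z[v],\qquad (b_x,b_y)\in v\Z[v]\quad\text{for }x\ne y .
\end{equation}

\subsection{Recollections on Soergel bimodules}

Let $\fh$ be the real representation of $W$ used in \cite{Soe,EW1}. It comes with linearly independent roots $\alpha_s\in\fh^*$ and linearly independent coroots $\alpha_s^\vee\in\fh$. Fix a regular dominant $\rho\in\fh$, meaning that $\la\alpha_s,\rho\ra>0$ for all $s$. Then $\la u(\alpha_s),\rho\ra>0$ whenever $us>u$.

Put $R=\Sym(\fh^*)$ and $\check R=\Sym(\fh)$, with generators in degree $2$. The shift $(1)$ lowers degrees by one, and juxtaposition denotes $\otimes_R$. Soergel bimodules are the summands of finite sums of shifts of products of the bimodules $B_s=R\otimes_{R^s}R(1)$. Let $\mu:B_s\to R$ be the multiplication map, which has degree $1$.

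By a \emph{form} on a Soergel bimodule we mean a nondegenerate symmetric $R$-valued form of degree zero which is bilinear for the right action and for which the left action is self-adjoint. On $B_s$ we use $\la f\otimes g,f'\otimes g'\ra=\partial_s(ff')gg'$, where $\partial_sf=(f-sf)/\alpha_s$. On a product $BB'$ we use $\la b\otimes c,b'\otimes c'\ra=\la\la b,b'\ra c,c'\ra$. Adjoints, written $f\mapsto f^*$, then commute with tensor products. Each $B_y$ is given its intersection form, obtained by restriction from $B_{s_1}\cdots B_{s_k}$ for a reduced word of $y$. We need the following facts.

\begin{enumerate}
\item[(S1)] \cite{Soe,EW1} The indecomposable Soergel bimodules are the shifts of the $B_y$. The split Grothendieck ring is $\cH$, with $[B_y]=b_y$ and $[B(1)]=v[B]$. Each space $\Hom^\bullet(B,B')$ is a graded free left $R$-module of finite rank. The space $\Hom^j(B_y,B_z)$ vanishes for $j\le0$, except that $\End^0(B_y)=\R$.

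\item[(S2)] (\cite{EW1}, or \cite[Theorem 3.4]{EW2} with first factor $B_s$.) If $sy>y$, then $B_sB_y$ is an orthogonal direct sum of unshifted bimodules $B_{y'}$ with $|y'|\equiv|y|+1 \pmod 2$. The form on $B_{y'}$ is $(-1)^{(|y|+1-|y'|)/2}$ times the intersection form.

\item[(S3)] If $sy<y$, then $B_sB_y\cong B_y(1)\oplus B_y(-1)$, and $\mu\otimes1:B_sB_y\to B_y$ is split surjective. Indeed, the first claim follows from (S1). The second is clear with $B_sB_{sy}$ in place of $B_y$, and it passes to summands.

\item[(S4)] \cite{Rou,LW} The Rouquier complexes $F_s=(B_s\xrightarrow{\mu}R(1))$ and $E_s=(R(-1)\xrightarrow{\mu^*}B_s)$, with $B_s$ in cohomological degree zero, are mutually inverse and satisfy the braid relations up to homotopy. Products along a reduced word define complexes $F_w$ and $E_w$, of classes $\delta_w$ and $\ol{\delta_w}$. The complex $\Hom^\bullet(F_w,E_{w'})$ is acyclic for $w\neq w'$. For $w=w'$ its cohomology is $R$, in cohomological degree zero.
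\end{enumerate}

\subsection{Graded Jordan--H\"older multiplicity spaces}\label{ssec:mult}

The category of \emph{Soergel modules} has the same objects as the category of Soergel bimodules, and the finite-dimensional morphism spaces $\R\otimes_R\Hom^\bullet(B,B')$. Soergel bimodules act on it on the right.

We record complexes by means of two gradings. Consider finite direct sums of symbols $U\boxtimes B$, with $U$ a finite-dimensional graded vector space and $B$ a Soergel module. A map $f\boxtimes g$ has bidegree $(i,j)$ if $f$ has degree $i$ and $g$ has degree $j$. A \emph{complex} is such a sum $C$ with an endomorphism $d$ of bidegree $(1,1)$ and square zero. Let $\sigma$ be the automorphism of $C$ that multiplies each homogeneous element of each $B$ by $(-1)^{\deg}$. It anticommutes with $d$. The product $CF$ with a complex of bimodules has differential $d\otimes1+\sigma\otimes d_F$.

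Maps from $C$ to $C'$ form a complex with differential
\begin{equation}\label{eq:partial}
\partial f=d'f-(-1)^jfd .
\end{equation}
We write $\Hom^i(C,C')$ for its cohomology in bidegree $(i,0)$, and call its elements \emph{morphisms of degree $i$}.\footnote{One recovers a complex in the usual sense by placing $U^i\otimes B(i)$ in cohomological degree $i$. The usual sign rules use the parity of $i$ instead of $j$. Since $d$ preserves $i-j$, the two rules give isomorphic tensor products and isomorphic Hom complexes.}

For a Soergel bimodule $B$, let $V_z(B)$ be the quotient of $\Hom^\bullet(B_z,B)$ by the radical of the pairing
\[
\Hom^\bullet(B,B_z)\times\Hom^\bullet(B_z,B)\to\End^\bullet(B_z)\to\End^0(B_z)=\R .
\]
By (S1), this is the graded multiplicity space of $B_z$ in $B$, and $V_z$ is an additive functor on Soergel modules. A form on $B$ induces the nondegenerate symmetric form on $V_z(B)$ that sends $(f,g)$ to the degree zero part of $g^*f$. With these forms $V_z$ commutes with adjoints.

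For a complex $C$, let $H_z(C)$ be the bigraded cohomology of $V_z(C)$. The class of $C$ in $\cH$ is
\begin{equation}\label{eq:class}
[C]=\sum_{z,i,j}(-1)^iv^{i-j}\dim H_z^{i,j}(C)\,b_z .
\end{equation}
We call $C$ \emph{perverse} if every $H_z(C)$ is concentrated in $j=0$. In that case we regard $H_z(C)$ as graded by $i$.

\begin{lem}\label{lem:faithful}
A morphism between perverse complexes that vanishes on every $H_z$ is zero. Idempotent endomorphisms of perverse complexes split.
\end{lem}

\begin{proof}
If $V_z(d)\ne0$, then some component of $d$ between indecomposable summands is invertible, and this pair of summands can be cancelled by Gaussian elimination. So a perverse complex $C$ is homotopy equivalent to one with underlying object $\bigoplus_zH_z(C)\boxtimes B_z$. Between two such objects, (S1) shows that there are no maps with $j=-1$, and that a map with $j=0$ is just a family of linear maps between the spaces $H_z$. Both claims follow.
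\end{proof}

\subsection{Tilting complexes}

Call a complex \emph{$F$-filtered} if it can be built from the $F_w$ using shifts of the $i$-grading, homotopy equivalences and termwise split extensions. Define \emph{$E$-filtered} complexes in the same way. A \emph{tilting complex} is a summand of a perverse complex that is both $F$-filtered and $E$-filtered. The following formula is standard; compare \cite{ARV}.

\begin{lem}\label{lem:hom}
Let $C$ and $C'$ be tilting complexes, with $[C']$ bar-invariant. The complex of maps from $C$ to $C'$ has cohomology only in $j=0$, and
\[
\grdim\Hom^\bullet(C,C')=(\kappa[C],\kappa[C']).
\]
\end{lem}

\begin{proof}
The complex $\Hom^\bullet(F_w,E_{w'})$ in (S4) is a bounded complex of graded free $R$-modules with free cohomology. So after passing to Soergel modules, its cohomology is $\R$ in bidegree $(0,0)$ if $w=w'$, and zero otherwise. The first claim follows by long exact sequences.

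For any two complexes, let $\chi$ be the Euler characteristic of the complex of maps between them, with bidegree $(i,j)$ weighted by $(-1)^iv^{i-j}$. It depends only on the two classes. It is linear in the second class, and semilinear for $v\mapsto v^{-1}$ in the first. We have just seen that $\{\delta_w\}$ and $\{\ol{\delta_w}\}$ are dual bases for $\chi$. Write $\kappa[C]=\sum a_w\delta_w$ and $\kappa[C']=\sum a'_w\delta_w$. Then $[C]=\sum a_w(-v^{-1})\delta_w$, and bar-invariance gives $[C']=\sum a'_w(-v)\ol{\delta_w}$. Hence $\chi=\sum a_w(-v)a_w'(-v)$. By the first claim, $\chi$ is also the value of $\grdim\Hom^\bullet(C,C')$ at $-v$.
\end{proof}

\subsection{The monodromy operator}\label{ssec:monodromy}

Monodromy is an instance of the operators of Eisenbud \cite{Eis}; see \cite{AMRW} for the setting of Hecke categories. Fix a basis $\{\omega_a\}$ of $\fh^*$. Given a complex $C$, lift $d$ to a map of bimodules, and write $d^2=\sum_a\omega_aN_a$ with $\omega_a$ acting on the left. The freeness in (S1) shows that each $N_a$ is uniquely determined as a map of Soergel modules. As $d$ commutes with $d^2$, the $N_a$ are closed. We set
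\[
N=N_\rho=\sum_a\la\omega_a,\rho\ra N_a\in\End^2(C).
\]

\begin{lem}\label{lem:natural}
The operator $N$ does not depend on the lift of $d$, and it commutes with all morphisms. For a Soergel bimodule $B$, the monodromy of $CB$ is $N\otimes1$.
\end{lem}

\begin{proof}
Lift a morphism $f:C\to C'$ to bimodules, and write $d'f-fd=\sum\omega_ah_a$. Then
\[
d'^2f-fd^2=\sum_a\omega_a(d'h_a+h_ad).
\]
So $N'_af-fN_a=\partial h_a$ as maps of Soergel modules. Taking $f=\id$ gives independence of the lift. The last claim is clear.
\end{proof}

\section{Tilting complexes and their Hodge theory}

We now prove Theorem \ref{thm:Hodge}. Section \ref{ssec:linear} contains the linear algebra. Section \ref{ssec:main} states the properties we need of deformed tilting complexes and deduces the theorems from them. Sections \ref{ssec:construction} and \ref{ssec:verification} establish these properties, and do not depend on the argument in Section \ref{ssec:main}.

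\subsection{Recollections on Lefschetz operators}\label{ssec:linear}

Let $H$ be a finite-dimensional graded real vector space with a nondegenerate symmetric form pairing $H^i$ with $H^{-i}$. Let $L$ be a self-adjoint operator of degree $2$. We say that $(H,L)$ \emph{satisfies hard Lefschetz} if $L^k:H^{-k}\to H^k$ is bijective for all $k\ge0$. It is enough to check injectivity. A vector $h\in H^{-k}$ is \emph{primitive} if $L^{k+1}h=0$.

For $D\in\Z$, we say that $(H,L)$ is \emph{polarised of type $D$} if it satisfies hard Lefschetz, if $H^i=0$ for $i\not\equiv D\pmod2$, and if
\[
(-1)^{(D-k)/2}\la h,L^kh\ra>0\qquad\text{for all nonzero primitive }h\in H^{-k}.
\]
Let $P$ be the space with basis $p_{-1},p_1$ in degrees $-1,1$, with $\la p_{-1},p_1\ra=1$, and with the operator $\eta:p_{-1}\mapsto p_1\mapsto 0$. The following facts are standard; see \cite[\S2]{EW1}.

\begin{enumerate}
\item[(L1)] Being polarised of type $D$ passes to orthogonal sums and to $L$-stable orthogonal summands. Multiplying the form by $(-1)^a$ changes the type to $D+2a$.
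\item[(L2)] Given hard Lefschetz and the parity condition, being polarised of type $D$ depends only on the signatures of the forms $\la-,L^k-\ra$ on the spaces $H^{-k}$. It is therefore an open condition on the form and the operator. It also propagates along any connected family in which hard Lefschetz holds throughout.
\item[(L3)] If $(H,L)$ is polarised of type $D$ and $\zeta>0$, then $(H\otimes P,\,L\otimes1+\zeta\otimes\eta)$ is polarised of type $D+1$.
\item[(L4)] A map of negative degree that commutes with $L$, between spaces satisfying hard Lefschetz, is zero.
\end{enumerate}

We also use a version of the limit argument in \cite[\S5]{EW1}.

\begin{lem}\label{lem:limit}
Let $(H,N)$ and $(A,N)$ be spaces with forms and self-adjoint operators as above. Let $m:H\to A$ be a surjection of degree $1$ that commutes with $N$ and satisfies $mm^*=0$. Suppose that $(A,N)$ is polarised of type $D$ and that $(\ker m/\im m^*,N)$ is polarised of type $D+1$. Then $(H,N+\zeta m^*m)$ is polarised of type $D+1$ for all large $\zeta$.
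\end{lem}

\begin{proof}
Choose a graded splitting $H=H_-\oplus H_0\oplus H_+$ with $H_+=\im m^*$ and $H_0\oplus H_+=\ker m$. For $t>0$, let $\gamma_t$ act on the three summands by $t$, $1$ and $t^{-1}$. Transport the form and the operator $N+t^{-2}m^*m$ by $\gamma_t$, to get
\[
\la\gamma_t-,\gamma_t-\ra\qquad\text{and}\qquad \gamma_t^{-1}N\gamma_t+m^*m .
\]
The operator $N$ preserves $\im m^*$ and $\ker m=(\im m^*)^\perp$, so both expressions converge as $t\to0$. Identify $H_-$ with $A\otimes p_{-1}$ using $m$, and $H_+$ with $A\otimes p_1$ using $m^*$. The limit is then the orthogonal sum of $A\otimes P$ and $\ker m/\im m^*$. Now apply (L3), (L1) and (L2).
\end{proof}

\subsection{The main Hodge-theoretic argument}\label{ssec:main}

The induction requires an operation that lengthens a tilting complex by a simple reflection. This operation is a functor only after the complexes have been deformed over $\check R$. The next proposition lists all that we use about the deformation.

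\begin{prop}\label{prop:formal}
There is an $\check R$-linear category $\cT$, whose morphism spaces are graded free $\check R$-modules of finite rank, with the following structure. Only $N$ depends on $\rho$.
\begin{enumerate}
\item There is an $\check R$-linear involution $f\mapsto f^*$ which fixes objects, preserves degrees and reverses composition. Every idempotent $e=e^*$ of degree zero has an image, that is, a morphism $\iota$ of degree zero with $\iota^*\iota=\id$ and $\iota\iota^*=e$. Every object has an endomorphism $N=N^*$ of degree $2$, and $N$ commutes with all morphisms.

\item There is a functor $X\mapsto\ol X$ to tilting complexes which sends $N$ to the monodromy and induces $\Hom^\bullet(X,X')\otimes_{\check R}\R\cong\Hom^\bullet(\ol X,\ol{X'})$. Each $\ol XB_y$ is perverse. A form on a Soergel bimodule $B$ induces a nondegenerate symmetric form on $H_z(\ol XB)$, compatibly with isometries, scalings and orthogonal sums in $B$. For these forms, $f^*$ acts as the adjoint of $f$.

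\item There is an object $\mathbf 1$ with $\ol{\mathbf 1}=R$ and $N=\rho$. The form on $H_y(\ol{\mathbf 1}B_y)=\R$ is positive.

\item For each $s\in S$ there is an $\R$-linear endofunctor $X\mapsto X\star s$ which preserves degrees, adjoints and $N$. There is a natural morphism $m:X\star s\to X$ of degree $1$ such that
\[
mm^*=\alpha_s^\vee,\qquad \lambda\star s=s(\lambda)+\la\alpha_s,\lambda\ra\, m^*m\quad\text{for }\lambda\in\fh .
\]

\item If $sy<y$, then $H_z(\ol{X\star s}\,B_y)=0$. If $sy>y$, then $m:H_z(\ol{X\star s}\,B_y)\to H_z(\ol XB_y)$ is surjective, and there is an isometry, natural in $X$,
\[
\ker m/\im m^*\cong H_z(\ol XB_sB_y).
\]
\end{enumerate}
\end{prop}

We refer to these properties as (P1)--(P5). Note that $\fh$ acts by zero on each $H_z(\ol XB)$, so $mm^*=0$ there.

Put $\ch X=\kappa[\ol X]$. The forms in (P2) show that $\grdim H_z(\ol XB_y)$ is invariant under $v\mapsto v^{-1}$. So applying $\kappa$ to \eqref{eq:class} gives
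\begin{equation}\label{eq:ch}
\ch(X)\,t_y=\sum_z\grdim H_z(\ol XB_y)\,t_z .
\end{equation}
In particular $\ch X$ is bar-invariant. Lemma \ref{lem:hom}, and (P5) with $y=\id$, now give
\begin{equation}\label{eq:homformula}
\grrk\Hom^\bullet(X,X')=(\ch X,\ch X'),\qquad \ch(X\star s)=\ch(X)\,b_s .
\end{equation}
Thus an object of character zero is zero. By (P2) and Lemma \ref{lem:faithful} we also have:
\begin{equation}\label{eq:detect}
\text{if $\Hom^{i-2}(X,X')=0$, each nonzero $f\in\Hom^i(X,X')$ is nonzero on some $H_z(\ol X)$.}
\end{equation}

For integers $a\equiv b\pmod 2$ write $\varepsilon(a,b)=(-1)^{(a-b)/2}$. Whenever this symbol appears, the congruence is part of the assertion. The statement we prove by induction is the following.

\begin{thm}\label{thm:induction}
There are objects $\bT_x\in\cT$ for $x\in W$, independent of $\rho$, such that the following hold. Here $T_x=\ol{\bT_x}$, and $y,z\in W$ are arbitrary.
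\begin{enumerate}
\item[$A(x)$] We have $\ch\bT_x=b_x$.
\item[$B(x)$] The pair $(H_z(T_xB_y),N)$ is polarised of type $|x|+|y|-|z|$.
\item[$C(x)$] There are finitely many $f_k\in\Hom^1(\bT_x,\bT_{w_k})$, with $|w_k|<|x|$, such that
\[
N=x^{-1}(\rho)+\sum_k\varepsilon(|x|-1,|w_k|)\,f_k^*f_k\quad\text{in }\End^2(\bT_x).
\]
\item[$D(x,s)$] The pair $(H_z(\ol{\bT_x\star s}\,B_y),\,N+\zeta m^*m)$ is polarised of type $|x|+1+|y|-|z|$ for all $\zeta>0$. If $xs>x$, this holds for $\zeta=0$ as well.
\item[$E(x,s)$] If $xs>x$, there are finitely many $g_k\in\Hom^0(\bT_{w_k},\bT_x\star s)$, with $|w_k|\le|x|+1$, such that
\[
\id=\sum_k\varepsilon(|x|+1,|w_k|)\,g_kg_k^*\quad\text{in }\End^0(\bT_x\star s).
\]
\end{enumerate}
\end{thm}

Statement $C(x)$ is the analogue of writing an ample class on a Richardson variety as a positive combination of divisors in the boundary of the Schubert variety. We isolate three steps of the induction as lemmas. In them we use, without comment, that $A(x)$ and $A(w)$ together with \eqref{eq:ortho} and \eqref{eq:homformula} force $\Hom^i(\bT_x,\bT_w)=0$ for $i\le0$, except that $\End^0(\bT_x)=\R$.

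\begin{lem}\label{lem:descent}
Suppose that $us<u$, and that $A(u)$ and $B(u)$ hold. Then there is a morphism $g\in\Hom^{-1}(\bT_u,\bT_u\star s)$ with
\begin{equation}\label{eq:descent}
mg=\id,\qquad g^*g=0,\qquad \id=gm+(m^*-\alpha_s^\vee g)\,g^* .
\end{equation}
Moreover, $D(u,s)$ holds.
\end{lem}

\begin{proof}
By \eqref{eq:mult} and \eqref{eq:homformula}, the lowest degree of $\Hom^\bullet(\bT_u,\bT_u\star s)$ is $-1$. Let $g$ be a nonzero morphism of that degree. Then $mg\in\End^0(\bT_u)$ is a scalar.

Suppose that $mg=0$, and use (P5) with $y=\id$. Then $g$ induces a map $H_z(T_u)\to H_z(T_uB_s)$ of degree $-1$ commuting with $N$. This map vanishes by $B(u)$ and (L4). So $g$ takes values in $\im m^*$, and since $m^*$ is injective, it induces an endomorphism of $H_z(T_u)$ of degree $-2$. This too vanishes by (L4). Hence $g$ is zero on every $H_z(T_u)$, which contradicts \eqref{eq:detect}. We may therefore rescale $g$ so that $mg=\id$.

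We have $g^*g\in\End^{-2}(\bT_u)=0$. Put $p=m^*-\alpha_s^\vee g$. Then $mp=0$ and $g^*p=\id$, so $gm$ and $pg^*$ are orthogonal idempotents. Their sum is self-adjoint, and its image has character $(v+v^{-1})b_u$. The complement has character zero, which proves \eqref{eq:descent}.

On multiplicity spaces $\alpha_s^\vee$ acts by zero. So $g$ and $m^*$ define an isometry
\[
H_z(T_uB_y)\otimes P\xrightarrow{\ \sim\ }H_z(\ol{\bT_u\star s}\,B_y).
\]
Under it, $N$ corresponds to $N\otimes1$ and $m^*m$ corresponds to $1\otimes\eta$. Now $D(u,s)$ follows from (L3).
\end{proof}

\begin{lem}\label{lem:ascent}
Suppose that $us>u$. Assume $A(w)$, $B(w)$ and $C(w)$ for $|w|\le|u|$, and $D(w,s)$ for $|w|<|u|$. Then $D(u,s)$ holds.
\end{lem}

\begin{proof}
By (P5) we may assume that $sy>y$. Put
\[
H=H_z(\ol{\bT_u\star s}\,B_y),\qquad D=|u|+|y|-|z|,\qquad L_\zeta=N+\zeta m^*m .
\]
By $B(u)$, the space $H_z(T_uB_y)$ is polarised of type $D$. By $B(u)$, (S2) and (L1), the space $H_z(T_uB_sB_y)$ is polarised of type $D+1$. So (P5) and Lemma \ref{lem:limit} show that $(H,L_\zeta)$ is polarised of type $D+1$ for large $\zeta$. By (L2) it remains to prove hard Lefschetz for every $\zeta\ge0$.

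Take $f_k$ and $w_k$ as in $C(u)$. Put $\phi_k=f_k\star s$ and $\varepsilon_k=\varepsilon(|u|-1,|w_k|)$. Applying $\star s$ to $C(u)$ and using (P4), we find that in $\End^2(\bT_u\star s)$
\begin{equation}\label{eq:factor}
N=(us)^{-1}(\rho)+c\,m^*m+\sum_k\varepsilon_k\phi_k^*\phi_k,\qquad c=\la u(\alpha_s),\rho\ra>0 .
\end{equation}
Since $m$ and $m^*$ are natural, each $\phi_k$ commutes with $L_\zeta$. On $H$ we also have $mL_\zeta=Nm$.

Let $r\ge1$, and let $h\in H^{-r}$ satisfy $L_\zeta^rh=0$. We must show that $h=0$. The vectors $mh$ and $\phi_kh$ are primitive of degree $1-r$, and \eqref{eq:factor} gives
\begin{equation}\label{eq:sum}
0=\la h,L_\zeta^rh\ra=(c+\zeta)\la mh,N^{r-1}mh\ra+\sum_k\varepsilon_k\la\phi_kh,L_\zeta^{r-1}\phi_kh\ra .
\end{equation}

Call $k$ \emph{exceptional} if $\zeta=0$ and $w_ks<w_k$. For such $k$, take $g$ as in Lemma \ref{lem:descent} for $w_k$. The vector $g^*\phi_kh\in H_z(T_{w_k}B_y)$ has degree $-r$ and is killed by $N^r$, so it vanishes by $B(w_k)$. Then \eqref{eq:descent} gives
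\begin{equation}\label{eq:exceptional}
\phi_kh=gm\phi_kh=gf_k\,mh .
\end{equation}
As $g^*g=0$, the $k$-th term of \eqref{eq:sum} is zero.

If $k$ is not exceptional, then $D(w_k,s)$ and (L1) show that the target of $\phi_k$, with its form multiplied by $\varepsilon_k$, is polarised of type $D$. The same is true of the target of $m$. So all remaining terms of \eqref{eq:sum} have the same sign, and each is zero only if its vector is zero. We conclude that $mh=0$ and that $\phi_kh=0$ for every non-exceptional $k$. By \eqref{eq:exceptional}, we have $\phi_kh=0$ for the exceptional $k$ too.

Since $mh=0$, the vector $h$ has an image $h'\in H_z(T_uB_sB_y)$ of degree $-r$. By the naturality in (P5), every $f_k$ kills $h'$. So $Nh'=0$ by $C(u)$, and $h'=0$ by hard Lefschetz. Hence $h=m^*h''$ for some $h''\in H_z(T_uB_y)$ of degree $-r-1$. Now $m^*f_kh''=\phi_kh=0$, and $m^*$ is injective, so every $f_k$ kills $h''$. As before, $Nh''=0$ and $h''=0$. Thus $h=0$.
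\end{proof}

\begin{lem}\label{lem:definite}
Suppose that $us>u$ and that $b_w$ occurs in $b_ub_s$. Assume $A(u)$, $D(u,s)$, $A(w)$ and $B(w)$. Then the dimension of $\Hom^0(\bT_w,\bT_u\star s)$ is the coefficient of $b_w$ in $b_ub_s$. The symmetric form $(f,g)\mapsto g^*f\in\R$ on this space is definite, of sign $\varepsilon(|u|+1,|w|)$.
\end{lem}

\begin{proof}
The dimension is given by \eqref{eq:mult}, \eqref{eq:ortho} and \eqref{eq:homformula}, which also show that there are no morphisms of negative degree. Let $f\ne0$. By \eqref{eq:detect}, $f$ is nonzero on some $H_z(T_w)$. This space is generated under $N$ by primitive vectors, so $fh\ne0$ for some primitive $h$, say of degree $-k$. Then $fh$ is primitive, and
\[
\la fh,N^kfh\ra=(f^*f)\,\la h,N^kh\ra .
\]
The two pairings are nonzero, with signs given by $D(u,s)$ at $\zeta=0$ and by $B(w)$. The ratio of these signs is $\varepsilon(|u|+1,|w|)$.
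\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:induction}]
Put $\bT_{\id}=\mathbf 1$. Then $A(\id)$, $B(\id)$ and $C(\id)$ hold by (P3). Now let $n\ge0$. Suppose that $\bT_w$ has been constructed and satisfies $A$, $B$ and $C$ for $|w|\le n$, and that $D$ and $E$ hold for $|w|<n$. Lemmas \ref{lem:descent} and \ref{lem:ascent} give $D(u,s)$ for $|u|=n$ and all $s$.

For each $x$ of length $n+1$, choose a factorisation $x=us$ with $|u|=n$. For each $w\ne x$ such that $b_w$ occurs in $b_ub_s$, choose a basis of $\Hom^0(\bT_w,\bT_u\star s)$ that is orthonormal up to the sign in Lemma \ref{lem:definite}. Let $g_k:\bT_{w_k}\to\bT_u\star s$ run over all these basis vectors. Then $g_k^*g_l=0$ for $k\ne l$, and $g_k^*g_k=\varepsilon(n+1,|w_k|)$. So
\[
e=\id-\sum_k\varepsilon(n+1,|w_k|)\,g_kg_k^*
\]
is a self-adjoint idempotent, and it does not depend on $\rho$. Define $\iota:\bT_x\to\bT_u\star s$ to be its image. Then $A(x)$ follows from \eqref{eq:mult}, and $B(x)$ follows from $D(u,s)$ at $\zeta=0$ and (L1).

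Next let $(u,s)$ be any pair with $|u|=n$ and $us>u$. Repeat this construction, now including $w=us$. The image of the resulting idempotent has character zero. This proves $E(u,s)$.

It remains to prove $C(x)$, where $x=us$ is the chosen factorisation. Restricting \eqref{eq:factor} along $\iota$ gives
\[
N=x^{-1}(\rho)+c\,(m\iota)^*(m\iota)+\sum_k\varepsilon(n-1,|w_k|)\,(\phi_k\iota)^*(\phi_k\iota),
\]
where the $w_k$ are now those of $C(u)$. The term $c\,(m\iota)^*(m\iota)$ has the required shape, with the morphism $\sqrt c\,m\iota:\bT_x\to\bT_u$.

If $w_ks<w_k$, take $g$ as in Lemma \ref{lem:descent} for $w_k$. Then $g^*\phi_k\iota$ lies in $\Hom^0(\bT_x,\bT_{w_k})=0$. So $\phi_k\iota$ factors through $g$ by \eqref{eq:descent}, and the $k$-th term vanishes because $g^*g=0$.

If $w_ks>w_k$, insert the identity $E(w_k,s)$ between $(\phi_k\iota)^*$ and $\phi_k\iota$. The $k$-th term becomes a signed sum of terms $f^*f$, with $f\in\Hom^1(\bT_x,\bT_{w'})$ and $|w'|\le|w_k|+1\le n$. The sign of such a term is
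\[
\varepsilon(n-1,|w_k|)\,\varepsilon(|w_k|+1,|w'|)=\varepsilon(n,|w'|),
\]
as required. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:DL}, \ref{thm:mixed} and \ref{thm:Hodge}]
The complex $T_x$ is tilting by (P2), and it is indecomposable because $\End^0(T_x)=\R$. Part 1 of Theorem \ref{thm:Hodge} follows from (P2), $A(x)$ and \eqref{eq:ch}. Parts 2 and 3 are $B(x)$. The Lefschetz decomposition then gives
\[
\xi_{x,y}^z=\sum_{k\ge0}\dim\{\text{primitive vectors in }H_z(T_xB_y)\text{ of degree }-k\}\cdot[k+1],
\]
where only $k\equiv|x|+|y|-|z|\pmod 2$ contribute. This is Theorem \ref{thm:mixed}, and its case $y=\id$ is Theorem \ref{thm:DL}.
\end{proof}

\subsection{Deformed tilting complexes}\label{ssec:construction}

We now construct the category in Proposition \ref{prop:formal}. Consider finite direct sums of symbols $M\boxtimes B$, where $M$ is a graded free right $\check R$-module of finite rank and $B$ is a Soergel bimodule. Maps from $M\boxtimes B$ to $M'\boxtimes B'$ form the bigraded space
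\[
\Hom^\bullet_{\check R}(M,M')\otimes_\R\Hom^\bullet(B,B').
\]
We assume that each $B$ has a form, and that each $M$ has a nondegenerate symmetric $\check R$-bilinear form of degree zero. Every map then has an adjoint. The sign automorphism $\sigma$ is defined as in Section \ref{ssec:mult}, and it is self-adjoint.

Let $\{\check\omega_a\}$ be the basis of $\fh$ dual to $\{\omega_a\}$. Put
\[
\Theta=\sum_a\check\omega_a\boxtimes\omega_a,
\]
where $\omega_a$ acts on $B$ on the \emph{right}. This endomorphism has bidegree $(2,2)$, is independent of the basis, and commutes with all maps. A \emph{deformed complex} is a sum $X$ as above, with a self-adjoint endomorphism $d$ of bidegree $(1,1)$, such that
\begin{equation}\label{eq:curved}
d^2+\Theta=\sum_a\omega_aN_a
\end{equation}
for some endomorphisms $N_a$, where now $\omega_a$ acts on the \emph{left}.

Modulo the left action of $\fh^*$ we have $d^2=-\Theta$. So the maps between two deformed complexes, taken modulo this left action, form a complex of free $\check R$-modules under \eqref{eq:partial}. As before, $\Hom^i(X,X')$ denotes its cohomology in bidegree $(i,0)$. Since $d$ is self-adjoint, taking adjoints is well defined on these spaces.

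Put $N=\sum_a\la\omega_a,\rho\ra N_a$. The left side of \eqref{eq:curved} is self-adjoint, so $N$ is self-adjoint. Since $\Theta$ commutes with all maps, the proof of Lemma \ref{lem:natural} shows that $N$ commutes with all morphisms. The reduction $\ol X=X\otimes_{\check R}\R$ kills $\Theta$. It is therefore a complex of Soergel modules, and $N$ reduces to its monodromy.

Our first example is $\mathbf 1=\check R\boxtimes R$, with the product forms and $d=0$. The left and right actions on $R$ agree, so $N_a=\check\omega_a$ and $N=\rho$.

We next define $\star s$. Write $\check\alpha=\alpha_s^\vee$. Given $M$, define two further free $\check R$-modules with forms:
\begin{itemize}
\item $M_s=M\otimes_{\check R^s}\check R(1)$, with $\la a\otimes f,a'\otimes f'\ra=\check\alpha^{-1}\big(\la a,a'\ra-s\la a,a'\ra\big)ff'$;
\item $M^s$, which is $M$ with $f\in\check R$ acting by $s(f)$, and with the form $s\la-,-\ra$.
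\end{itemize}
There are natural maps $m:M_s\to M$ and $\tilde m:M_s\to M^s$ of degree $1$. They and their adjoints are given by
\begin{align*}
m(a\otimes f)&=af,& m^*(a)&=\tfrac12(a\check\alpha\otimes1+a\otimes\check\alpha),\\
\tilde m(a\otimes f)&=a\,s(f),& \tilde m^*(a)&=\tfrac12(a\check\alpha\otimes1-a\otimes\check\alpha).
\end{align*}
For $\lambda\in\fh$, write $\lambda'$ for the endomorphism of $M_s$ or $M^s$ induced by the action of $\lambda$ on $M$. On $M^s$ we have $\lambda'=s(\lambda)$. The formulas above give
\begin{equation}\label{eq:dots}
mm^*=\check\alpha,\qquad \tilde m\tilde m^*=\check\alpha',\qquad m\tilde m^*=0,\qquad \tilde mm^*=0 .
\end{equation}
On $M_s$ we have
\begin{equation}\label{eq:forcing}
\lambda'-s(\lambda)=\la\alpha_s,\lambda\ra\,m^*m,\qquad \lambda'-\lambda=\la\alpha_s,\lambda\ra\,\tilde m^*\tilde m .
\end{equation}
It suffices to check \eqref{eq:forcing} for $s$-invariant $\lambda$ and for $\lambda=\check\alpha$, and both cases are immediate. The same computation applies to $\mu:BB_s\to B$. For $\omega\in\fh^*$, write $\omega'$ for the endomorphism of $BB_s$ induced by the right action of $\omega$ on $B$. Then, with unprimed elements acting on the right,
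\begin{equation}\label{eq:forcingB}
\mu\mu^*=\alpha_s,\qquad \omega'-s(\omega)=\la\omega,\check\alpha\ra\,\mu^*\mu .
\end{equation}

Define an additive functor by the orthogonal sum
\[
(M\boxtimes B)\star s=(M_s\boxtimes B)\oplus(M^s\boxtimes BB_s).
\]
It commutes with adjoints and with the left action of $R$. It has a natural self-adjoint endomorphism of bidegree $(1,1)$,
\[
d_s=\tilde m\boxtimes\mu^*+\tilde m^*\boxtimes\mu,
\]
which exchanges the two summands.

\begin{lem}\label{lem:square}
We have $d_s^2=\Theta\star s-\Theta$.
\end{lem}

\begin{proof}
On the first summand, \eqref{eq:forcing} and \eqref{eq:forcingB} give
\[
\Theta\star s-\Theta=\sum_a(\check\omega_a'-\check\omega_a)\boxtimes\omega_a=\tilde m^*\tilde m\boxtimes\alpha_s=d_s^2 .
\]
On the second summand, $\Theta=\sum_as(\check\omega_a)\boxtimes s(\omega_a)=\sum_a\check\omega'_a\boxtimes s(\omega_a)$. So \eqref{eq:forcingB} and \eqref{eq:dots} give
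\[
\Theta\star s-\Theta=\sum_a\check\omega_a'\boxtimes(\omega_a'-s(\omega_a))=\check\alpha'\boxtimes\mu^*\mu=d_s^2 .\qedhere
\]
\end{proof}

For a deformed complex $(X,d)$, we give $X\star s$ the self-adjoint endomorphism
\[
d_{X\star s}=d\star s+(\sigma\star s)\,d_s .
\]
By naturality, $d_s$ commutes with $d\star s$ and with $\sigma\star s$, while $\sigma$ anticommutes with $d$. Lemma \ref{lem:square} therefore gives
\[
d_{X\star s}^2+\Theta=(d^2+\Theta)\star s .
\]
So $X\star s$ is a deformed complex, and its operator $N$ is $N\star s$. For the same reasons $\partial(f\star s)=(\partial f)\star s$ for every map $f$, so $\star s$ acts on morphisms.

Let $m:X\star s\to X$ be $m\boxtimes1$ on the first summand and zero on the second. By \eqref{eq:dots} it is closed and satisfies $mm^*=\check\alpha$. The identity $\lambda\star s=s(\lambda)+\la\alpha_s,\lambda\ra m^*m$ holds on the first summand by \eqref{eq:forcing}, and on the second because $\lambda'=s(\lambda)$ there. This establishes (P4) for all deformed complexes.

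For a word $\underline x=(s_1,\dots,s_k)$, not necessarily reduced, put
\[
\bT_{\underline x}=(\cdots(\mathbf 1\star s_1)\cdots)\star s_k .
\]
We define an object of $\cT$ to be a pair $(\bT_{\underline x},e)$, with $e\in\End^0(\bT_{\underline x})$ a self-adjoint idempotent. The morphisms from $(X,e)$ to $(X',e')$ are $e'\Hom^\bullet(X,X')e$, and $(X,e)\star s=(X\star s,e\star s)$. Properties (P1) and (P4) then hold in $\cT$.

\begin{rem}
The reduction of $\mathbf 1\star s$ is the complex $R\xrightarrow{\mu^*}B_s\xrightarrow{\mu}R$, in degrees $i=-1,0,1$. The square of its differential is $\alpha_s$. So $N$ maps the first copy of $R$ to the last by the positive scalar $\la\alpha_s,\rho\ra$. Thus $H_{\id}$ is the cohomology of a projective line with an ample class, and $H_s$ is the cohomology of a point. These are the two Richardson varieties that \cite{BH} attaches to this tilting object.
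\end{rem}

\subsection{Verification of the formal properties}\label{ssec:verification}

It remains to prove (P2), (P3) and (P5). For a deformed complex $X$ and a bimodule $B$ with a form, the space $V_z(\ol XB)$ has a nondegenerate symmetric form for which the differential is self-adjoint. This induces a nondegenerate form on $H_z(\ol XB)$, with the compatibilities stated in (P2). For $X=\mathbf 1$ we get (P3).

The other properties come from a three-step filtration of $\ol{X\star s}$. After applying $\otimes_{\check R}\R$, the modules $M^s$ and $M$ coincide, and we have $\tilde m=m$ and $\tilde m^*=m^*$. Since $\check R=\check R^s\oplus\check R^s\check\alpha$, the sequence
\[
0\to\ol M\xrightarrow{m^*}\ol{M_s}\xrightarrow{m}\ol M\to0
\]
is exact. So $\im m^*\subset\ker m\subset\ol{X\star s}$ is a termwise split filtration by subcomplexes. Its outer subquotients are copies of $\ol X$ with shifted $i$-grading, and its middle subquotient is $\ol XB_s$. Reading off the differential, we find
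\begin{equation}\label{eq:triangles}
\ker m\cong\ol XF_s,\qquad \ol{X\star s}/\im m^*\cong\ol XE_s .
\end{equation}

\begin{lem}\label{lem:perverse}
For every word $\underline x$ and every $y\in W$, the complex $\ol{\bT_{\underline x}}B_y$ is perverse, and \emph{(P5)} holds for $X=\bT_{\underline x}$.
\end{lem}

\begin{proof}
The complexes $\ol{\mathbf 1}B_y=B_y$ are perverse. Suppose that $\ol XB_y$ is perverse for all $y$. We show that (P5) holds for $X$ and that each $\ol{X\star s}\,B_y$ is perverse; the lemma then follows by induction on the word.

The filtration above gives a spectral sequence converging to $H_z(\ol{X\star s}\,B_y)$. Up to shifts of the $i$-grading, its first page is
\[
H_z(\ol XB_y)\longrightarrow H_z(\ol XB_sB_y)\longrightarrow H_z(\ol XB_y),
\]
with maps induced by $\sigma\otimes\mu^*\otimes1$ and $\sigma\otimes\mu\otimes1$.

Suppose that $sy<y$. By (S3) and its adjoint, the first map is injective and the second is surjective. The middle term has twice the dimension of each outer term. So the sequence is exact, and $H_z(\ol{X\star s}\,B_y)=0$.

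Suppose that $sy>y$. By (S2), all three terms are concentrated in $j=0$. Every differential raises $j$ by one, so the spectral sequence degenerates. Hence $\ol{X\star s}\,B_y$ is perverse, $m$ is surjective on $H_z$, and $\ker m/\im m^*\cong H_z(\ol XB_sB_y)$. This isomorphism is natural, because $f\star s$ preserves the filtration and induces $f$ on the subquotients. It is an isometry, because at the level of chains $\im m^*$ is orthogonal to $\ker m$, and the induced form on the middle subquotient is the form of $\ol XB_sB_y$.
\end{proof}

\begin{lem}\label{lem:tilting}
For every word $\underline x$, the complex $\ol{\bT_{\underline x}}$ is tilting.
\end{lem}

\begin{proof}
It is perverse by Lemma \ref{lem:perverse}. We show by induction on the word that $\ol{\bT_{\underline x}}F_w$ is $F$-filtered for every $w\in W$. This is clear for the empty word. Assume it for $X$, and use \eqref{eq:triangles} and (S4).

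If $sw>w$, then $\ol{X\star s}\,F_w$ has the subcomplex $\ol XF_sF_w\simeq\ol XF_{sw}$, with quotient a shift of $\ol XF_w$. If $sw<w$, then it has the quotient $\ol XE_sF_w\simeq\ol XF_{sw}$, with kernel a shift of $\ol XF_w$. In both cases it is $F$-filtered. Exchanging the roles of $E$ and $F$ shows that each $\ol{\bT_{\underline x}}E_w$ is $E$-filtered. Now take $w=\id$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:formal}]
Let $X=\bT_{\underline x}$ and $X'=\bT_{\underline x'}$. The complex of maps from $X$ to $X'$, graded by $j$, is a bounded complex of graded free $\check R$-modules of finite rank. Its reduction is the complex of maps from $\ol X$ to $\ol{X'}$. The class of $\ol{X'}$ is a product of elements $t_s$, so it is bar-invariant. By Lemmas \ref{lem:tilting} and \ref{lem:hom}, the reduction has cohomology only in $j=0$.

After cancelling contractible summands, we may assume that the differential of the complex of maps reduces to zero. The complex is then concentrated in $j=0$. So $\Hom^\bullet(X,X')$ is free of finite rank, and it reduces to $\Hom^\bullet(\ol X,\ol{X'})$. Together with Lemmas \ref{lem:perverse} and \ref{lem:tilting}, this proves (P2) and (P5) for the objects $\bT_{\underline x}$.

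For a general object $(X,e)$, define the reduction to be the summand of $\ol X$ cut out by $e$, which exists by Lemma \ref{lem:faithful}. By Lemma \ref{lem:natural}, its monodromy is the restriction of $N$. Since $e$ is self-adjoint, it cuts out orthogonal summands of the spaces $H_z(\ol XB)$, so the restricted forms are nondegenerate. Summands of graded free $\check R$-modules are free, and the maps in (P5) are natural. So (P2) and (P5) pass to $(X,e)$.
\end{proof}

\end{document}
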